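\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hP}{\widehat{\Pi}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\lambda}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

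\begin{document}

\title{Acceptability and the functoriality of $\ell$-adic companions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drinfeld proved that the pro-semisimple completion of the fundamental group of a smooth variety over a finite field does not depend on $\ell$. We prove that the homomorphism induced by a morphism of varieties does not depend on $\ell$ either. In other words, companions of $G$-local systems commute with pullback for every reductive group $G$, acceptable or not. It follows that the monodromy group of a subvariety is independent of $\ell$ as a subgroup of $G$ up to conjugacy. On a curve, the same holds for the $G$-valued Langlands parameter at a place where inertia has finite image.
\end{abstract}

\maketitle

\section{Introduction}

The theory of companions seeks to show that the $\ell$-adic local systems on a smooth variety $X$ over a finite field of characteristic $p$ do not depend on the prime $\ell\neq p$. It starts with Deligne's conjecture \cite[1.2.10]{D2}. Companions were constructed for curves by L.~Lafforgue \cite{Laf}, and in higher dimension by Drinfeld \cite{Dr1}, building on \cite{D3}. Local systems with values in a reductive group $G$ came later. Chin \cite{Ch} proved that the identity component of the monodromy group is independent of $\ell$, and Drinfeld \cite{Dr2} proved the same for the whole pro-semisimple completion of $\pi_1(X)$. His theorem gives every semisimple $G$-local system with algebraic Frobenius eigenvalues a canonical companion at each finite place $\la\nmid p$ of $\Qb$. We call the resulting family \emph{coherent} (Definition \ref{df coh}).

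These results concern one variety at a time. The purpose of this paper is to show that they are compatible with morphisms $f:Y\to X$. For $\GL_n$ this follows at once from the Chebotarev theorem. In general, Frobenius traces only show that the companion of a pullback and the pullback of a companion are \emph{locally conjugate}, that is, conjugate element by element. This is enough if $G$ is acceptable in the sense of Larsen \cite{Lar}, but most groups are not \cite{Yu}. For instance, the adjoint representation of $\SO_5$ and its conjugate under $\mathrm{O}_{10}$ are locally conjugate in $\SO_{10}$, while their images are not conjugate subgroups. So even for connected monodromy groups, the traces on $Y$ do not determine the answer. The same obstacle is met by Kisin and Zhou \cite{KZ}. They compare $G$-valued Weil--Deligne representations over function fields when inertia is unipotent, and they point to the failure of acceptability beyond that case. To our knowledge, compatibility with morphisms was not known for general $G$.

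\begin{thm*}
Let $f:Y\to X$ be a morphism of smooth, geometrically connected, quasi-projective varieties over a finite field, and let $G$ be a reductive group over $\Qb$, possibly disconnected. If $(\rho_\la)$ is a coherent $G$-valued family on $X$, then the semisimplifications of the $f^*\rho_\la$ form a coherent family on $Y$.
\end{thm*}

Our starting point is the method by which Matringe \cite{Mat} proves converse theorems for Langlands parameters: traces in all representations give local conjugacy, and acceptability turns it into global conjugacy. We cannot assume that $G$ is acceptable, but a homomorphism with dense image behaves as if it were (Section \ref{sec acc}). We therefore enlarge $\pi_1(Y)$ by adjoining Haar-random elements of the monodromy group of $X$, and we apply the method to the enlarged group.

For this we need the averages of products of traces of words in the random elements to be independent of $\ell$. Such an average is not a Frobenius trace. It is the holonomy of a flat section around a self-intersection of an auxiliary variety. In Section \ref{sec gram} we place it in the intersection matrix of two curves on a surface. The determinant of this matrix is controlled by the discriminants of two irreducible orthogonal local systems, and these are global modulo squares by Section \ref{sec disc}. By varying the self-intersections of the curves, we recover the holonomy itself in Section \ref{sec loops}. This gives our main result, Theorem \ref{thm main}. A local variant is Theorem \ref{thm local}.

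Several ingredients have antecedents. Haar averages of characters are used as invariants of a subgroup by Larsen and Pink \cite{LP}. Invariants of tuples and partial Frobenius morphisms are central in \cite{VL}. Ancona \cite{An} compares quadratic spaces of cycles at all primes, and Nebe and Parker \cite{NP} attach discriminants to orthogonal characters of finite groups. We do not treat $\ell=p$.

\section{Preliminaries}

We fix a finite field $k$ of characteristic $p$ and an embedding $\Qb\subset\BC$. A \emph{variety} is a smooth, geometrically connected, quasi-projective scheme over $k$, and a \emph{point} is a $\bar k$-point. The letter $\la$ denotes a finite place of $\Qb$ prime to $p$, and $\Qb_\la\supset\Qb$ is the corresponding algebraic closure of $\BQ_\ell$. For a number field $E$, the letter $v$ denotes a finite place of $E$ prime to $p$.

\subsection{Compatible systems}\label{sec sys}

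A \emph{system} on a variety is a family $U=(U_\la)$ of lisse $\Qb_\la$-sheaves, pure of weight $0$, whose Frobenius traces lie in a fixed number field and do not depend on $\la$. By \cite{D2}, each $U_\la$ is geometrically semisimple. The dimension of its geometric invariants can be read off from the $L$-function, so it does not depend on $\la$. Hence neither does geometric irreducibility. In statements of a geometric nature we replace $k$ by finite extensions without comment. Through finitely many given points there is a smooth geometrically connected curve on which $U$ has the same geometric invariants, and on which it stays irreducible if it was so \cite[Proposition 2.17]{Dr1}.

An \emph{orthogonal $E$-system} is a family $(V_v)$ of lisse $E_v$-sheaves of weight $0$, with Frobenius traces in $E$ independent of $v$, such that each $V_v$ is geometrically absolutely irreducible and carries a nondegenerate symmetric form with values in $E_v$. A family $(x_v)\in\prod_v E_v$ is \emph{global modulo squares} if there is $r\in E^\times$ with $x_v\in rE_v^{\times2}$ for all $v$.

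We also use systems on quotient stacks $[X_0/\Gamma]$ with $\Gamma$ finite. Choose a smooth projective geometrically connected $B$ of positive dimension on which $\Gamma$ acts freely \cite[Proposition 15]{Se}. Then $(X_0\times B)/\Gamma$ is a variety, and it maps to $[X_0/\Gamma]$ with fibres $B$. Pulling back to it does not change monodromy groups, and points with isomorphic images can be lifted compatibly. We refer to this as the \emph{Godeaux--Serre construction}.

\subsection{Coherent families}

Let $\Pi_X$ be the fundamental group of a variety $X$, and let $W_X\subset\Pi_X$ be its Weil group, with degree map $\deg:W_X\to\BZ$. A \emph{Frobenius element} is a conjugate of a positive power of the Frobenius at a closed point. For a reductive group $G$, the \emph{class} of an element is its image in the quotient $G/\!/G^\circ$ by conjugation. The following is \cite[Theorem 1.4.1]{Dr2}.

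\begin{thm}\label{thm dr}
There are a pro-semisimple group $\hP_X$ over $\Qb$, with component group $\Pi_X$, and homomorphisms $r_\la:\Pi_X\to\hP_X(\Qb_\la)$ with the following properties. Each $r_\la$ identifies $\hP_X\otimes\Qb_\la$ with the $\la$-adic pro-semisimple completion of $\Pi_X$. For every Frobenius element $\xi$, the class of $r_\la(\xi)$ is a $\Qb$-point independent of $\la$. An automorphism of $\hP_X$ which fixes all these classes is conjugation by an element of $\hP_X^\circ$.
\end{thm}

If $R$ is a representation of $\hP_X$, then $(R\circ r_\la)$ is a system, by \cite{Laf} and \cite{D3}. A \emph{level} is a quotient $G$ of finite type of $\hP_X$. We denote by $G^g$ the Zariski closure in $G$ of the geometric fundamental group. It contains $G^\circ$, and $G/G^g$ is finite cyclic. We put $\hW_X=\hP_X\times_{\widehat\BZ}\BZ$ and write $G^W$ for its image in $G\times\BZ$. Thus $G^W$ is an extension of $\BZ$ by $G^g$.

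Now let $G$ be any reductive group over $\Qb$. A homomorphism to $G$ is \emph{semisimple} if the Zariski closure of its image is reductive. Let $\rho:W_X\to G(\Qb_\la)$ be continuous and geometrically semisimple. We recall two standard consequences of \cite[1.3]{D2}. First, there is a unipotent element $u$ commuting with the image of $\rho$ such that $\rho^{ss}=\rho\, u^{-\deg}$ is semisimple, and $\rho^{ss}$ is a limit of $G^\circ$-conjugates of $\rho$. Second, if $\rho$ is semisimple, then $\rho=h\circ r_\la$ for a unique homomorphism $h:\hW_X\to G$ over $\Qb_\la$.

\begin{df}\label{df coh}
A family $\rho_\la:W_X\to G(\Qb_\la)$ is \emph{coherent} if there is a semisimple homomorphism $h:\hW_X\to G$ over $\Qb$ such that $\rho_\la$ is $G^\circ$-conjugate to $h\circ r_\la$ for every $\la$.
\end{df}

\begin{lem}\label{lm fin}
Let $R$ be a faithful representation of $G$, and let $R_0$ be a semisimple representation of $\hW_X$ over $\Qb$. The homomorphisms $h:\hW_X\to G$ with $R\circ h\simeq R_0$, over any algebraically closed extension of $\Qb$, factor through $H^W$ for a single level $H$. They form finitely many $G^\circ$-conjugacy classes, and each class has a member defined over $\Qb$.
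\end{lem}
\begin{proof}
They factor through the image of $R_0$, which has a finitely generated Zariski dense subgroup. An orbit of $\GL(R)$ on $\GL(R)^n$ meets $G^n$ in finitely many $G^\circ$-orbits, by Richardson's tangent space argument \cite{Ri}. These orbits are the irreducible components of a $\Qb$-variety.
\end{proof}

An irreducible representation of $\hW_X$ is a representation of $\hP_X$ twisted by a character $\alpha^{\deg}$. So the lemma shows that a semisimple $\rho$ with algebraic Frobenius eigenvalues belongs to a coherent family. This family is unique up to conjugacy.

\section{A consequence of Drinfeld's uniqueness theorem}\label{sec disc}

We first put the last assertion of Theorem \ref{thm dr} in finite form.

\begin{lem}\label{lm uniq}
Let $G$ be a level of $X$.
\begin{enumerate}
\item For every large enough level $G_1$ there is a finite set $\Sigma$ of Frobenius elements with the following property. Every automorphism of $G_1$ fixing the classes of $\Sigma$ induces on $G$ conjugation by an element of $G^\circ$.
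\item One can choose $G_1$ and $\Sigma$ so that the same holds for degree-preserving automorphisms of $G_1^W$, with $G^W$ in place of $G$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\mathrm{Aut}(G)/\mathrm{Int}(G^\circ)$ is finite because $G^\circ$ is semisimple. Let $A(G)$ be the subgroup acting trivially on $G/\!/G^\circ$. Its elements fix all characters, so they preserve all normal subgroups, and the $A(G)$ form an inverse system. An element of the limit lifts to an automorphism of $\hP_X$, by the usual compactness argument for cosets of algebraic groups. The limit is therefore trivial by Theorem \ref{thm dr}. Hence $A(G_1)\to A(G)$ is trivial for large $G_1$. Frobenius classes are Zariski dense in $G_1/\!/G_1^\circ$, so finitely many of them cut out $A(G_1)$. This proves (1).

Let $m=|G_1/G_1^g|$. A degree-preserving automorphism of $G_1^W$ multiplies the central element $(1,m)$ by an element of the finite group $Z(G_1^g)$. So it fixes $(1,m')$, where $m'=m|Z(G_1^g)|$. The quotient $G_2=G_1^W/\langle(1,m')\rangle$ is a level with $G_2^W=G_1^W$, and (2) follows from (1) applied to $G_2$.
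\end{proof}

\begin{prop}\label{prop disc}
Let $(V_v)$ be an orthogonal $E$-system of even rank on a variety $X$. Then the determinants of the quadratic forms on the $V_v$ are global modulo squares.
\end{prop}
\begin{proof}
For $\la\mid v$ put $V_\la=V_v\otimes\Qb_\la$. Its monodromy group has semisimple identity component. So $V_\la\simeq R\circ r_\la$ for an irreducible orthogonal representation $R$ of $\hP_X$ which is independent of $\la$. Let $G$ be the image of $R$. The Lagrangian subspaces of $R$ fall into two families, each preserved by $G^\circ$ and by scalars. By Schur's lemma, these are canonically identified with the two families of $V_\la$.

An element $\sigma\in\Gal(\Qb/E)$ gives a semilinear similitude $V_\la\to V_{\sigma\la}$, hence a permutation $\epsilon_\la(\sigma)=\pm1$ of the two families. We have $\epsilon_\la(\sigma\tau)=\epsilon_{\tau\la}(\sigma)\epsilon_\la(\tau)$. On the decomposition group of $\la$, the character $\epsilon_\la$ is the one attached to the signed determinant of $V_v$. It is therefore enough to show that $\epsilon_\la$ is independent of $\la$ and trivial on an open subgroup.

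Take $G_1$ and $\Sigma$ as in Lemma \ref{lm uniq}(1). Adding Galois conjugates, we may assume that $G_1$ has a faithful representation with rational Frobenius traces. Then there is an isomorphism $i_\la:\sigma^*G_1\to G_1$ taking $\sigma\circ r_\la$ to $r_{\sigma\la}$, and up to $G_1^\circ$-conjugacy it is defined over $\Qb$. By Schur's lemma, $\epsilon_\la(\sigma)$ depends only on the induced isomorphism $\sigma^*G\to G$ modulo $\mathrm{Int}(G^\circ)$.

For each Frobenius element, $i_\la$ takes the $\sigma$-conjugate of its class to its class. So $i_\la i_{\la'}^{-1}$ fixes the classes of $\Sigma$, and $\epsilon_\la(\sigma)=\epsilon_{\la'}(\sigma)$. Finally let $E_1\supset E$ be a number field over which $G_1$, $R$, the two families and the classes of $\Sigma$ are defined. If $\sigma$ fixes $E_1$, then $i_\la$ is an automorphism of $G_1$ fixing these classes, so $\epsilon_\la(\sigma)=1$.
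\end{proof}

\section{Acceptability of dense homomorphisms}\label{sec acc}

Following \cite[Section 7]{Mat}, one may call a homomorphism acceptable when every locally conjugate homomorphism is globally conjugate to it. The next lemma says that dense homomorphisms have this property up to automorphisms of the target. It is enough to test local conjugacy on positive words of degree zero.

\begin{lem}\label{lm acc}
Let $\deg:K^W\to\BZ$ be a continuous surjection of Lie groups with compact kernel $K^g$. Let $\Lambda$ be a group with a homomorphism $\deg:\Lambda\to\BZ$. Let $\mathsf M\subset\Lambda$ be a submonoid which generates $\Lambda$ as a group and satisfies $\deg\mathsf M=\BZ$. Let $\varphi,\varphi':\Lambda\to K^W$ be degree-preserving homomorphisms, and assume that $\varphi$ has dense image. If $\varphi(w)$ and $\varphi'(w)$ are $K^g$-conjugate for all $w\in\mathsf M$ of degree $0$, then $\varphi'=\alpha\circ\varphi$ for a degree-preserving automorphism $\alpha$ of $K^W$.
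\end{lem}
\begin{proof}
Given $b\in\mathsf M$, choose $b'\in\mathsf M$ with $\deg(bb')=0$. Then $b^{-1}=b'(bb')^{-1}$. In the compact group $K^g\times K^g$, the inverse of $(\varphi,\varphi')(bb')$ is a limit of its positive powers. It follows that, for any $w\in\Lambda$ of degree $0$, the pair $(\varphi,\varphi')(w)$ is a limit of images of elements of $\mathsf M$ of degree $0$.

Let $\Gamma$ be the closure of $(\varphi,\varphi')(\Lambda)$. By the above, its elements of degree $0$ are pairs of conjugate elements. So both projections of $\Gamma$ are injective. The first is surjective by density and compactness. Thus $\Gamma$ is the graph of a continuous injective endomorphism $\alpha$ which preserves degrees. An injective endomorphism of the compact Lie group $K^g$ is surjective, so $\alpha$ is an automorphism.
\end{proof}

\section{A consequence of results of Brylinski and Gabber}\label{sec gram}

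Let $V$ be an orthogonal $E$-system on a variety $\cX$. For $i=1,2$, let $g_i:Z_i\to\cX$ be a morphism of varieties such that the geometric invariants of $g_i^*V_v$ form a line $E_va_i$. By semisimplicity $\langle a_i,a_i\rangle\neq0$. Let $(z_{1j},z_{2j})_j$ be a finite list of pairs of points, with repetitions allowed, such that $g_1(z_{1j})=g_2(z_{2j})$. We put
\[
\kappa_v=\frac{\big(\sum_j\langle a_1(z_{1j}),a_2(z_{2j})\rangle\big)^2}{\langle a_1,a_1\rangle\,\langle a_2,a_2\rangle}\in E_v .
\]

\begin{prop}\label{prop gram}
For all integers $m$ and $N\geq1$, there are integers $n_1\equiv n_2\equiv m \pmod N$ such that $(n_1n_2-\kappa_v)_v$ is global modulo squares.
\end{prop}
\begin{proof}
\emph{Step 1: tameness.} Fix a place $v_0\mid\ell_0$, and a finite Galois \'etale cover $\cX'\to\cX$, with group $\Gamma$, on which $V_{v_0}$ has pro-$\ell_0$ monodromy. Replace $\cX$ by $(\cX'\times B)/\Gamma$ as in the Godeaux--Serre construction, and replace the $Z_i$ by their pullbacks. The $\Gamma$-cover now comes from the projective variety $B/\Gamma$. So $V_{v_0}$ is tame on every curve mapping to $\cX$. By \cite[Theorem 9.8]{D1}, the same is true of every $V_v$.

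\emph{Step 2: a surface.} Multiplying $Z_i$ by $\BA^1$, we may assume that the marked points on $Z_i$ are distinct. By Section \ref{sec sys} we may then assume that $Z_1$ and $Z_2$ are affine curves. Glue them along the marked pairs, and add a disjoint affine curve mapping to $\cX$ on which $V$ is irreducible. The resulting nodal curve embeds as a closed subscheme of $\cX\times\BA^{r}$ for some $r$. By \cite[Theorem 7]{AK}, applied repeatedly, it lies on a smooth irreducible surface $S^\circ$. The system $V$ is geometrically absolutely irreducible on $S^\circ$.

Choose a smooth projective compactification $S$ of $S^\circ$, with boundary $D$, such that $D$ and the closures of the two curves form a simple normal crossings divisor. We write $Z_1,Z_2$ for these closures. They meet exactly at the glued points. By Step 1 and \cite[Theorem 4.4]{KS}, each $V_v$ is tame along $D$. Blowing up further points of $Z_i\cap S^\circ$, we arrange that $(Z_i^2)_S\equiv-m\pmod N$.

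\emph{Step 3: a family of quadratic spaces.} Let $C$ be an elliptic curve with a nontrivial geometric \'etale double cover, and let $L$ be the associated sheaf of rank one. Put $P=S\times C$, with boundary $D\times C$. All intersection cohomology below has coefficients in $V_v\boxtimes L$. Since $H^*(C_{\bar k},L)=0$, we have $\IH^*(P)=0$.

Let $\mathcal O(1)$ be ample on $P$, and let $n$ be a large multiple of $N$. Let $\mathbf U\subset|\mathcal O(n)|$ be the open set of smooth surfaces $Q$ which are transversal to all strata of the boundary. By tameness and Abhyankar's lemma, the intersection complex is \'etale locally constant in the directions along the strata. It therefore restricts to the intersection complex of any transversal smooth subvariety, purity holds for such a subvariety, and the spaces $\IH^2(Q)(1)$ form a lisse sheaf $\cH_v$ on $\mathbf U$. This sheaf is pure of weight $0$ and carries a perfect symmetric pairing. By Gabber's theorem \cite{Fu}, its Frobenius traces lie in $E$ and are independent of $v$. As $\mathbf U$ is geometrically connected, all geometric fibres of $\cH_v$ are isometric.

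Fix distinct points $o,o',o''$ of $C$, and consider the two curves
\[
Z_A=(Z_1\times o)\cup(Z_2\times o),\qquad Z_B=(Z_1\times o')\cup(Z_2\times o).
\]
We allow ourselves to add the component $Z_1\times o''$ to both. Let $Z$ be one of these curves, and let $\mathbf U_Z\subset\mathbf U$ be the set of surfaces containing $Z$. It is open in a linear subspace. It is nonempty by \cite[Theorem 7]{AK}, because $Z$ is nodal and transversal to the boundary. Each component of $Z$, with its section $a_i$ and a vector of norm $1$ in the fibre of $L$, has a cycle class in $\IH^2(Q)(1)$. These classes span a geometrically constant subsheaf $\mathcal C_Z$ of $\cH_v|_{\mathbf U_Z}$. After a finite extension of $k$, it is constant for all $v$.

\emph{Step 4: the cycle classes are linearly independent, $\mathcal C_Z$ is nondegenerate, and $\mathcal C_Z^\perp$ is zero or geometrically absolutely irreducible.} Let $P'\to P$ be obtained by blowing up the components of $Z$ one after the other. For large $n$, the sections of $\mathcal O(n)$ vanishing on $Z$ define a morphism $h$ from $P'$ to a projective space. Its image is the blow-up of $P$ along $Z$. It contracts one line above each node of $Z$ and is an isomorphism onto its image elsewhere. These lines avoid the boundary. So $h$ is small, and the direct image $\mathcal P$ of the intersection complex of $P'$ is a pure, geometrically absolutely irreducible perverse sheaf. The inverse image of a general hyperplane maps isomorphically to a member $Q$ of $\mathbf U_Z$.

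By the blow-up formula and the vanishing of $\IH^*(P)$, the space $\IH^2(P')(1)$ is the direct sum of the lines of invariants of the components of $Z$. Restriction to $Q$ sends these lines to the cycle classes. By the weak and hard Lefschetz theorems for $\mathcal P$, restriction is injective and its image is nondegenerate. By the global invariant cycle theorem, this image is the space of all geometric invariants of $\cH_v|_{\mathbf U_Z}$. For these three theorems see \cite{BBD}. Finally, the Radon transform is an equivalence on perverse sheaves modulo constant ones (\cite[Theorem 5.5]{Br}, \cite[Chapter IV]{KW}). So the geometrically semisimple sheaf $\cH_v|_{\mathbf U_Z}$ has at most one nonconstant irreducible factor. This proves Step 4.

\emph{Step 5: determinants.} The sheaves $\mathcal C_{Z_A}^\perp$ and $\mathcal C_{Z_B}^\perp$ have the same rank. Adding $Z_1\times o''$ if necessary, we make this rank even. Each of them is then zero or an orthogonal $E$-system of even rank, so Proposition \ref{prop disc} applies to it. Since the fibres of $\cH_v$ are isometric, the ratio of the Gram determinants of the cycle classes for $Z_A$ and $Z_B$ is global modulo squares.

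By the normal bundle sequence, a copy of $Z_i$ has self-intersection $-n_i$ on $Q$, where
\[
n_i=n\deg\mathcal O(1)|_{Z_i\times o}-(Z_i^2)_S\equiv m\pmod N .
\]
Its cycle class therefore has square $-n_i\langle a_i,a_i\rangle$. The classes of $Z_1\times o$ and $Z_2\times o$ pair to $\sum_j\langle a_1(z_{1j}),a_2(z_{2j})\rangle$, because these curves meet transversally away from the boundary. Disjoint curves have orthogonal classes. The ratio of the Gram determinants is thus $1-\kappa_v/(n_1n_2)$.
\end{proof}

\section{Traces of loops}\label{sec loops}

Let $g:Z\to\cX$ be a morphism of varieties, or a morphism of quotient stacks induced by an equivariant map. A \emph{loop} consists of two points $z,z'$ of $Z$ and an isomorphism $g(z')\simeq g(z)$. Let $U$ be a system on $\cX$, and let $M_\la$ be the space of geometric invariants of $g^*U_\la$. We denote by $t_\la(U)$ the trace of
\[
M_\la\longrightarrow (U_\la)_{g(z')}\simeq (U_\la)_{g(z)}\longrightarrow M_\la ,
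\]
where the last map is the projection along the nontrivial isotypic components. We say that $t(U)$ is \emph{finite-valued} if all the $t_\la(U)$ lie in one finite subset of $\Qb$.

\begin{prop}\label{prop orth}
Let $V$ be a geometrically irreducible system with a nondegenerate symmetric form, and suppose that $\dim M_\la=1$. If $c_\la=t_\la(V)$ is finite-valued, then it is independent of $\la$.
\end{prop}
\begin{proof}
By the Godeaux--Serre construction we may assume that $Z$ and $\cX$ are varieties of positive dimension. If $a$ spans $M_\la$, then $c_\la=\langle a(z),a(z')\rangle/\langle a,a\rangle$.

\emph{Step 1: the coefficient field.} Extend $k$ so that the field $E$ generated by the Frobenius traces of $V$ is as small as possible. For $\la\mid v$, the $E_v$-algebra spanned by the monodromy of $V_\la$ is central simple. It contains the projector on $M_\la$, which has rank one, so it is split. Thus $V$ comes from an orthogonal $E$-system $(V_v)$, and $c_\la$ is the image of an element $c_v\in E_v$. In particular $c_{\sigma\la}=\sigma(c_\la)$ for $\sigma\in\Gal(\Qb/E)$.

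Let $\sigma$ be an embedding of $E$ in $\Qb$ other than the inclusion. The conjugate system $V^\sigma$ is not geometrically isomorphic to $V$. Otherwise the two would differ by a constant character, of order at most $2$ by self-duality, and this would contradict the minimality of $E$. By the orthogonality relations of \cite{D2}, their trace functions are not proportional on $\cX(k_d)$ for large $d$, where $[k_d:k]=d$. Replace $k$ by such a $k_d$, for all $\sigma$ at once. The quotients of traces at $k$-points then generate $E$. So for large $J$, the products of $J$ such traces span $E$ over $\BQ$. Let $\Theta$ be the additive monoid generated by these products. Its closure in each $E_v$ is an open subgroup.

\emph{Step 2: tests.} Call $T\in E[x]$ a \emph{test} if $(T(c_v))_v$ is global modulo squares. We claim that for every $v$ and all $c\neq c'$ in $E_v$, there is a test $T$ such that $T(c)T(c')$ is nonzero and has odd valuation.

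Let $\Delta$ and $\Delta'$ be the diagonal and the graph of Frobenius in $\cX\times\cX$. On each of them, $V\boxtimes V$ has a line of geometric invariants. These lines are spanned by the identity and by the Frobenius isomorphism, and both vectors have norm $\operatorname{rk}V$. At a $k$-point, which lies on both $\Delta$ and $\Delta'$, they pair to the trace of Frobenius. Apply Proposition \ref{prop gram} to $V^{\boxtimes(2J+1)}$, with $Z_1=Z\times\Delta^J$ and $Z_2=Z\times\Delta'^J$. As marked pairs take $(z,z')$ or $(z,z)$ in the first factor, and $k$-points in the others. Put $e=(\operatorname{rk}V)^J$. For all $\theta_0,\theta_1\in\Theta$ and all $m,N$, we obtain a test
\[
T(x)=e^2n_1n_2-(\theta_1x+\theta_0)^2\qquad\text{with } n_1\equiv n_2\equiv m\pmod N .
\]

Choose $\theta_1\neq0$ such that $\theta_1c$ lies in the closure $\overline\Theta\subset E_v$, and put $\delta=\theta_1(c'-c)$. Choose an integer $m\neq0$ with $em\in\overline\Theta$ and $2em+\delta\neq0$. Let $\varepsilon\in E_v^\times$ be small. We can take $\theta_0$ arbitrarily close to $em+\varepsilon-\theta_1c$, and $n_1,n_2$ arbitrarily close to $m$. Then $T(c)$ and $T(c')$ are arbitrarily close to
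\[
-\varepsilon(2em+\varepsilon)\qquad\text{and}\qquad-(\delta+\varepsilon)(2em+\delta+\varepsilon).
\]
The valuation of their product is that of $\varepsilon$ plus a constant. This proves the claim.

\emph{Step 3: conclusion.} For each test $T$, choose $r_T\in E^\times$ with $T(c_v)\in r_TE_v^{\times2}$ for all $v$. Call $c\in\Qb$ \emph{frequent} if the set of $v$ such that $c_\la=c$ for some $\la\mid v$ has positive upper density. Frequent elements exist because $c_\la$ is finite-valued, and they are permuted by $\Gal(\Qb/E)$.

If $c$ is frequent, then all the elements $r_TT(c)$ are local squares on one set of places of $E(c)$ of positive upper density. By the Chebotarev theorem, they lie in finitely many square classes of $E(c)$. Suppose that $c\neq c'$ are both frequent. Then the products $T(c)T(c')$ lie in finitely many square classes of $E(c,c')$, so they all have even valuation outside one finite set of places. This contradicts Step 2 at a suitable $v$ which splits completely in $E(c,c')$.

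So there is a single frequent element $c$. It lies in $E$, and $c_v=c$ on a set of density one. Hence $r_TT(c)$ is a square in $E$ for every test $T$. It follows that $T(c)T(c_v)$ is a square in $E_v$ for every $T$ and every $v$. By Step 2, $c_v=c$ for every $v$.
\end{proof}

\begin{thm}\label{thm loop}
Let $U$ be a geometrically irreducible system on $\cX$. If $t(U)$ and $t(U^\vee)$ are finite-valued, then $t_\la(U)$ is independent of $\la$.
\end{thm}
\begin{proof}
We may assume that $m=\dim M_\la\geq1$. Let $\BZ/3\BZ$ act trivially on $\cX$. Let $U_1$ be the twist of $U$ by a nontrivial character of this group, on the quotient stack $\cX_1$. Composing the loop with an element of $\BZ/3\BZ$ multiplies its operator by any prescribed cube root of unity $\zeta$.

On $\cX_2=[\cX_1^m/S_m]$ put $U_2=U_1^{\boxtimes m}\otimes\mathrm{sgn}$. Its invariants on $Z_2=[Z^m/S_m]$ form the line $\bigwedge^mM_\la$. Use the given loop in the first factor and a constant loop in the others. This loop has trace $\zeta t_\la(U)/m$ on $U_2$ and $\zeta^{-1}t_\la(U^\vee)/m$ on $U_2^\vee$. The system $U_2$ is geometrically irreducible. It is not geometrically self-dual, because of the action of $\BZ/3\BZ$.

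On $[\cX_2^2/S_2]$ put
\[
V=(U_2\boxtimes U_2^\vee)\oplus(U_2^\vee\boxtimes U_2).
\]
This system is geometrically irreducible, and the duality between its two summands is a symmetric form. Its invariants on $[Z_2^2/S_2]$ form a line. Using the loop in the first factor only, we get
\[
t_\la(V)=\frac{\zeta\, t_\la(U)+\zeta^{-1}t_\la(U^\vee)}{2m}.
\]
By Proposition \ref{prop orth} this is independent of $\la$. Two values of $\zeta$ give the result.
\end{proof}

\section{A functoriality theorem for companions}\label{sec main}

\begin{thm}\label{thm main}
Let $f:Y\to X$ be a morphism of varieties, and let $G$ be a reductive group over $\Qb$. If $(\rho_\la)$ is a coherent $G$-valued family on $X$, then $((f^*\rho_\la)^{ss})$ is a coherent family on $Y$.
\end{thm}

We begin with some reductions and notation. A homomorphism from $\hW_X$ to a reductive group factors through $G^W$ for some level $G$. So we may assume that $G$ is a level of $X$, and consider the homomorphisms $r_\la:W_X\to G^W(\Qb_\la)$. Choose $G_1$ and a finite set $\Sigma_X$ for $G$ as in Lemma \ref{lm uniq}(2).

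The pullback of $r_\la$ to $Y$ is geometrically semisimple by purity. At level $G_1$, its semisimplification is $f_\la\circ r_\la$ for a degree-preserving homomorphism $f_\la:\hW_Y\to G_1^W$. Let $R$ be a faithful representation of $G_1$. The representations $R\circ f_\la\circ r_\la$ have the same Frobenius traces, so the $R\circ f_\la$ all come from one representation over $\Qb$. By Lemma \ref{lm fin}, the $f_\la$ factor through $H^W$ for a single level $H$ of $Y$. They fall into finitely many $G_1^\circ$-conjugacy classes, and after conjugation they are defined over $\Qb$. We must show that they all become $G^\circ$-conjugate in $G^W$.

Choose $H_1$ and $\Sigma_Y$ for $H$ as in Lemma \ref{lm uniq}(2). Let $\xi_1,\dots,\xi_a$ be Frobenius elements of $X$ containing $\Sigma_X$, and let $\xi_{a+1},\dots,\xi_b$ be Frobenius elements of $Y$ containing $\Sigma_Y$. We take at least two of each. We also require that they generate $\pi_0(G_1^W)$ and $\pi_0(H_1^W)$ respectively. This is possible by the Chebotarev theorem, since these groups are virtually cyclic.

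Let $K\subset G_1(\BC)$ and $L\subset H_1(\BC)$ be maximal compact subgroups. Define $K^g,K^W,L^g,L^W$ as the corresponding subgroups of $G_1^g,G_1^W,H_1^g,H_1^W$. By purity, the class of $\xi_i$ is represented by an element $\bar\xi_i$ of $K^W$ or of $L^W$. For the same reason, after a conjugation over $\BC$ we have $f_\la(L^W)\subset K^W$.

Let $\Lambda$ be the free group on symbols $s_i,t_i$ for $1\leq i\leq b$, with $\deg s_i=\deg\xi_i$ and $\deg t_i=0$. Let $\mathsf M$ be the monoid generated by the \emph{blocks} $s_i^nt_i$, $n\in\BZ$. Define $\Lambda_Y$ and $\mathsf M_Y$ in the same way, using only the indices $i>a$. Equip
\[
\Omega=\prod_{i\leq a}(K^\circ)^2\times\prod_{i>a}(L^\circ)^2
\]
with its Haar probability measure. For $\omega=(k_i,k_i')_i\in\Omega$, consider the assignment
\[
s_i\mapsto k_i\bar\xi_ik_i^{-1},\qquad t_i\mapsto k_ik_i',\qquad\text{so that}\qquad s_i^nt_i\mapsto k_i\bar\xi_i^{\,n}k_i' .
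\]
It defines $\psi_\omega:\Lambda_Y\to L^W$. After applying $f_\la$ for $i>a$, it also defines $\varphi_{\omega,\la}:\Lambda\to K^W$.

\begin{prop}\label{prop mom}
Let $w_j\in\mathsf M$ and $w_j'\in\mathsf M_Y$ be finitely many words of degree $0$. Let $A_j$ and $A'_j$ be irreducible representations of $G_1^g$ and $H_1^g$. Then
\[
I_\la=\int_\Omega\ \prod_j\tr A_j\big(\varphi_{\omega,\la}(w_j)\big)\prod_j\tr A'_j\big(\psi_\omega(w'_j)\big)\,d\omega
\]
is independent of $\la$.
\end{prop}
\begin{proof}
The integral can be computed algebraically, with Reynolds operators. It is an algebraic number, and it depends only on the $G_1^\circ$-conjugacy class of $f_\la$. So it is finite-valued, and the same holds when all the representations are replaced by their duals. By Theorem \ref{thm loop}, it is enough to express $I_\la$ as the trace of a loop.

Let $\Fr$ be the Frobenius morphism. Let $\Phi$ be the canonical isomorphism, of degree one, from the fibre functor at a point to the fibre functor at its image under $\Fr$. Write $\xi_i=\gamma_i\Phi^{d_i}\gamma_i^{-1}$, where $\gamma_i$ is a geometric path from a point fixed by $\Fr^{d_i}$ to the base point. Let $X'\to X$ and $Y'\to Y$ be the geometrically connected covers on which the geometric monodromy groups are $G_1^\circ$ and $H_1^\circ$. Lift each $\gamma_i$ and each $\gamma_i^{-1}$ to the appropriate cover. This gives $2b$ \emph{letters}, indexed by $\nu$. Each letter is a variety $Z_\nu\in\{X',Y'\}$ together with a path $p_\nu$ from a point $z_\nu$ to a point $z'_\nu$.

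In each of our words, substitute $\gamma_i\Phi^{nd_i}\gamma_i^{-1}$ for the block $s_i^nt_i$. Using $\Phi p=\Fr(p)\Phi$, move all the powers of $\Phi$ to one end. They cancel, since the word has degree $0$. The word becomes a closed chain of paths $g(p_\nu)$ in $X$ or in $Y$. Here $g$ is the covering map, followed possibly by $f$, and then by a power $\Fr^e$. Applying a sufficiently divisible power of $\Fr$ to the chain does not change its trace, so we may assume that all the exponents $e$ are nonnegative.

Let $O$ be the set of all occurrences of letters in all these chains. An occurrence $o$ comes with a variety $T_o\in\{X,Y\}$ and a map $g_o:Z_{\nu(o)}\to T_o$. It also comes with the representation $A_o$ attached to its word, which defines a geometrically irreducible system on $T_o$ after a finite extension of $k$. Let $\sigma$ be the permutation of $O$ which sends each occurrence to the next one in its chain. Put
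\[
\cX=\Big[\prod_{o\in O}T_o\Big/\langle\sigma\rangle\Big],\qquad U=\mathop{\boxtimes}_{o\in O}A_o,\qquad Z=\prod_\nu Z_\nu,\qquad g=(g_o)_{o}.
\]
The system $U$ is geometrically irreducible. The chains are closed, so $\sigma$ identifies the images of $z'=(z'_\nu)$ and $z=(z_\nu)$. This is our loop.

The trace of $\sigma$ composed with a tensor product of operators is the product of the traces along the cycles of $\sigma$. Moreover, the projection on the geometric invariants of $Z$ is the tensor product over $\nu$ of the averaging operators of $G_1^\circ$ or $H_1^\circ$, each acting diagonally on all the occurrences of $\nu$. Hence $t_\la(U)$ is given by the same expression as $I_\la$, with two differences. The element $\bar\xi_i$ is replaced by $r_\la(\xi_i)$, and in the words $w_j$ the pullback of $r_\la$ to $Y$ has not been semisimplified.

Neither difference changes the value. The expression is regular in these data. It is invariant under $G_1^\circ$-conjugation of the pullback, because the elements with $i\leq a$ are averaged. So we may pass to the semisimplification, which is a limit of conjugates. The expression is also invariant under separate conjugation of each $r_\la(\xi_i)$ by $G_1^\circ$ or $H_1^\circ$. So it depends only on the classes of these elements. Thus $t_\la(U)=I_\la$, and likewise for the duals.
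\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix $\la$ and $\la'$. To $\omega\in\Omega$ attach the conjugacy classes of all the elements $\varphi_{\omega,\la}(w)\in K^g$ and $\psi_\omega(w')\in L^g$, for $w\in\mathsf M$ and $w'\in\mathsf M_Y$ of degree $0$. This is a continuous map from $\Omega$ to a product of spaces of conjugacy classes. By Proposition \ref{prop mom} and the Peter--Weyl theorem, the pushforward of the Haar measure is the same for $\la$ and for $\la'$. The support of this pushforward is the image of $\Omega$. So for every $\omega$ there is $\omega'$ such that $\varphi_{\omega',\la'}$ is locally conjugate to $\varphi_{\omega,\la}$ on the elements of $\mathsf M$ of degree $0$, and $\psi_{\omega'}$ is locally conjugate to $\psi_\omega$ on those of $\mathsf M_Y$.

A compact connected semisimple group is topologically generated by two elements. So we can choose $\omega$ such that $\varphi_{\omega,\la}$ and $\psi_\omega$ have dense images. Lemma \ref{lm acc} gives degree-preserving automorphisms $\alpha$ of $K^W$ and $\beta$ of $L^W$ with
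\[
\varphi_{\omega',\la'}=\alpha\circ\varphi_{\omega,\la},\qquad\psi_{\omega'}=\beta\circ\psi_\omega .
\]
Restricting the first equality to $\Lambda_Y$ and using density, we get $f_{\la'}\circ\beta=\alpha\circ f_\la$.

The automorphisms $\alpha$ and $\beta$ extend to $G_1^W$ and $H_1^W$ over $\BC$. The image of $s_i$ lies in the class of $\xi_i$ for both $\omega$ and $\omega'$. So $\alpha$ fixes the classes of $\Sigma_X$, and $\beta$ fixes those of $\Sigma_Y$. By Lemma \ref{lm uniq}(2), $\alpha$ induces on $G^W$ conjugation by an element of $G^\circ$, and $\beta$ induces on $H^W$ conjugation by an element of $H^\circ$. Therefore $f_\la$ and $f_{\la'}$ are $G^\circ$-conjugate in $G^W$, over $\BC$ and hence over $\Qb$.
\end{proof}

\begin{cor}
In the setting of Theorem \ref{thm main}, there are reductive subgroups $H^g\subset H\subset G$ over $\Qb$ with the following property. For every $\la$, after conjugation by $G^\circ(\Qb_\la)$, the arithmetic and geometric monodromy groups of $(f^*\rho_\la)^{ss}$ are $H\otimes\Qb_\la$ and $H^g\otimes\Qb_\la$.
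\end{cor}
\begin{proof}
Take the Zariski closures of the images of $\hW_Y$ and of its part of degree $0$.
\end{proof}

\begin{rem}
Suppose that $G$ is connected, that the $\rho_\la$ have Zariski dense image, and that their Frobenius classes are algebraic and independent of $\la$. Then $(\rho_\la)$ is coherent. Indeed $\rho_\la$ differs from the companion of any other member by an automorphism of $G$ which fixes all characters, and such an automorphism is inner. So the theorem applies to compatible systems with dense image in the usual sense.
\end{rem}

\section{A local variant}

Let $X$ be a curve, let $x$ be a closed point of its smooth completion, and let $W_x$ be the Weil group of the completion of $k(X)$ at $x$. For $G=\GL_n$, the restriction of a compatible system to $W_x$ is independent of $\la$ by \cite[Theorem 9.8]{D1}. For general $G$, this result only gives local conjugacy of the parameters. Local conjugacy does not imply global conjugacy even for parameters with finite image \cite[Section 7]{Mat}.

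\begin{thm}\label{thm local}
Let $(\rho_\la)$ be a coherent $G$-valued family on $X$. Suppose that the inertia group at $x$ has finite image under one $\rho_{\la_0}$. Then there is a homomorphism $\varphi:W_x\to G(\Qb)$, with finite image on inertia, such that the Frobenius semisimplification of $\rho_\la|_{W_x}$ is $G^\circ$-conjugate to $\varphi$ for every $\la$.
\end{thm}
\begin{proof}
Coherence is preserved by finite extensions of $k$, so we may assume that $x$ is rational. Choose a finite Galois \'etale cover $X'\to X$, with group $\Gamma$, on which $\rho_{\la_0}$ is unramified above $x$. Let $X''$ be the union of $X'$ and the points above $x$ in its smooth completion. Put $T=(X''\times B)/\Gamma$ as in the Godeaux--Serre construction, and let $T^\circ$ be the part of $T$ above $X$.

The pullback of $\rho_{\la_0}$ to $T^\circ$ extends to $T$, where it belongs to a coherent family $(\rho^T_\la)$. By Theorem \ref{thm main}, the pullbacks of $(\rho_\la)$ and of $(\rho^T_\la)$ to $T^\circ$ are both coherent. They share a member, so they agree up to conjugacy.

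The reduced fibre $Y$ of $T$ above $x$ is a variety. Its Weil group surjects on $W_x/I'$, where $I'$ is the inertia group of $X''$ at a point above $x$. The restriction of $\rho^T_\la$ to $Y$ is the inflation of $\rho_\la|_{W_x}$. By Theorem \ref{thm main}, the semisimplifications of these restrictions are conjugate to $h\circ r_\la$ for a single $h:\hW_Y\to G$. Their geometric monodromy is finite, so $h$ is trivial on the identity component. Hence $h\circ r_\la$ is the same homomorphism $W_x/I'\to G(\Qb)$ for all $\la$.
\end{proof}

\begin{rem}
Theorem \ref{thm local} allows any reductive group and arbitrary wild ramification, but it requires the monodromy operator $N$ to vanish. The opposite case, where inertia is unipotent and $N$ is arbitrary, is treated in \cite{KZ}. We have not proved the statement when $N$ and the finite part of inertia are both nontrivial. The loops would then pass through the boundary, and Proposition \ref{prop gram} does not cover that situation.
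\end{rem}

\end{document}
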